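\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\Sb}{\mathcal S}
\newcommand{\UU}{\mathcal U}
\newcommand{\XX}{\mathcal X}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ovl}{\overline}

\begin{document}

\title[The strong bifurcation locus is not locally connected]
{The strong bifurcation locus of rational maps is not locally connected}
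\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The support of the bifurcation measure plays, in the moduli space of
rational maps of degree $d$, the role that the boundary of the Mandelbrot
set plays in the quadratic family. We show that for every $d\ge2$ this
support is not locally connected, and that the points where local
connectivity fails are dense in it. The set of maps without attracting
cycles is not locally connected at the same points. The obstruction does
not involve escaping critical orbits. It comes from satellite cycles of the
two periodic points into which a parabolic point splits.
\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of the quadratic family $z^2+c$ is organized around the
MLC problem, the local connectivity of the Mandelbrot set $\MM$ or,
equivalently, of its boundary. This boundary has a natural counterpart in
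the space of all rational maps of a given degree: the strong bifurcation
locus, where all critical points bifurcate independently.

We settle the question of local connectivity for this locus. The answer is
negative in every degree and in every open part of the locus.

\subsection{The strong bifurcation locus}
Fix $d\ge2$ and let $\RR_d$ be the space of M\"obius conjugacy classes of
rational maps of degree $d$; it has dimension $2d-2$. Let $L(f)$ be the
Lyapunov exponent of $f$ with respect to its measure of maximal entropy.
The function $L$ is continuous and plurisubharmonic, and the support of
$dd^cL$ is the bifurcation locus \cite{DeM}. The \textit{bifurcation
measure} of Bassanelli and Berteloot \cite{BB} and the \textit{strong
bifurcation locus} are
\[
\mu_{\rm bif}=(dd^cL)^{2d-2},\qquad \Sb_d=\operatorname{supp}\mu_{\rm bif}.
\]
In the family $z^2+c$ the same construction gives a multiple of the
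harmonic measure of $\MM$, whose support is $\partial\MM$.

The set $\Sb_d$ can be described without potential theory. A rational map
is \textit{strictly postcritically finite} if each of its critical orbits
lands on a repelling cycle. By \cite{BE2} and \cite{BG}, $\Sb_d$ is the
closure of the set of such maps, just as $\partial\MM$ is the closure of
the set of Misiurewicz parameters. In particular, $\Sb_d$ is contained in
the closed set
\[
\NN_d=\{f\in\RR_d:\ f\text{ has no attracting cycle}\}.
\]
The size of $\Sb_d$ is well studied: it has full Hausdorff dimension
\cite{Ga1} and even positive volume \cite{AGMV}. To our knowledge, the
analog of the MLC problem,
\[
\text{is $\Sb_d$ locally connected?}
\]
has been open for every $d$.

\subsection{Main results}

\begin{theorem}[MLC fails for rational maps]
\label{th:main1}
For every $d\ge2$ the set $\Sb_d$ is not locally connected. Moreover, the
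points at which $\Sb_d$ is not locally connected are dense in $\Sb_d$.
\end{theorem}

The points we find are maps with a parabolic cycle. Strictly postcritically
finite maps accumulate on them but are cut off from them by maps with
attracting cycles. The next theorem makes this precise.

\begin{theorem}[Isolation of parabolic maps]
\label{th:main2}
Let $\OO\subset\RR_d$ be an open set that meets $\Sb_d$. There are a map
$f_0\in\OO\cap\Sb_d$ and a neighborhood $\UU$ of $f_0$ such that every map
in the connected component of $f_0$ in $\NN_d\cap\UU$ has a parabolic
cycle.
\end{theorem}

\begin{cor}
\label{cor:main}
No set $\XX$ with $\Sb_d\subset\XX\subset\NN_d$ is locally connected. This
applies to $\NN_d$ and to the closure of the set of maps whose Julia set is
the whole sphere.

No compact subset of $\Sb_d$ with non-empty interior in $\Sb_d$ is a
continuous image of a torus, or of any other locally connected compact
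metric space.
\end{cor}

Thus no neighborhood in $\Sb_d$ can be continuously parametrized by a torus
of ``external angles''.

Parabolic implosion has been used against local connectivity since Lavaurs
\cite{La} proved that the connectedness locus of cubic polynomials is not
locally connected. This is the closest earlier result. Theorems of the same
kind hold for real cubic polynomials \cite{EY}, for the multicorns
\cite{HS}, and for the bundle of filled Julia sets over $\MM$ \cite{Wa};
see \cite{Br} for a Kleinian counterpart. In these polynomial examples the
locus is cut by parameters for which a marked orbit escapes to infinity.
Near a point of $\Sb_d$ there is no persistent Fatou component that could
play the role of the basin of infinity. Nor is it enough to find small
copies of polynomial loci in $\RR_d$: a critical orbit that leaves a small
Julia set need not become passive, so the gaps of a copy may be bridged by
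other parts of $\Sb_d$. In dynamical planes such bridging does occur.
Roesch \cite{Ro} found locally connected Julia sets of rational maps that
contain non-locally connected small Julia sets.

\subsection{Walls of satellites}
Let us describe our obstruction informally. Under perturbation a simple
parabolic fixed point splits into two fixed points with multipliers
$e^{2\pi i\alpha}$ and $e^{2\pi i\alpha'}$. The sum
\[
\kappa=1/\alpha+1/\alpha'
\]
stays close to an invariant of the unperturbed map. (The same use of the
index formula underlies Epstein's examples of discontinuity of mating, see
\cite{Q}.) If neither fixed point is attracting, then $1/\alpha$ and
$1/\alpha'$ lie in the closed upper half-plane. Hence $1/\alpha$ is
confined to a horizontal strip of height $\im\kappa$, and approaching the
parabolic map means going to infinity along this strip.

When $1/\alpha$ lies in a disc tangent from above to the real line at a
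large integer $N$, the first fixed point has an attracting satellite cycle,
as in the component attached to the main cardioid of $\MM$ at angle $1/N$.
The radius of the disc does not depend on $N$. The second fixed point
gives similar discs hanging from the upper side of the strip. If $\kappa$
is small and nearly imaginary, the two rows of discs overlap and form
infinitely many walls across the strip.

It remains to find such parabolic points everywhere in $\Sb_d$ and to show
that $\Sb_d$ has points between the walls. The last claim needs a proof:
a parabolic map at which all critical points are active may lie outside the
support of the bifurcation measure \cite{IM}.

\subsection{Outline of the paper and conventions}
\textbf{In Section \ref{sec:background}} (Background) we state the known
results that we use: transversality at strictly postcritically finite maps,
basic facts on stability, and the theory of horn maps and Lavaurs maps.

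\textbf{In Section \ref{sec:walls}} (Wall construction) we produce
satellite cycles by an index count and prove Proposition \ref{prop:walls},
which is a criterion for the conclusion of Theorem \ref{th:main2}.

\textbf{In Section \ref{sec:slices}} (Biquadratic slices) we find a
parabolic point with $\kappa=0$ in the family $(u^2+a)^2+b$. Then we show
that this family is a limit of rescaled return maps near every point of
$\Sb_d$.

\textbf{In Section \ref{sec:proof}} we construct strictly postcritically
finite maps between the walls and prove Theorems \ref{th:main2} and
\ref{th:main1}.

We identify a rational map with its conjugacy class when no confusion can
arise. Superattracting cycles count as attracting. A space is
\textit{locally connected at} a point if the point has arbitrarily small
connected neighborhoods. We do not require these neighborhoods to be open,
so we disprove the weaker of the two usual forms of this property.

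\section{Background: bifurcations and parabolic points}
\label{sec:background}

\subsection{Strictly postcritically finite maps}
We call a strictly postcritically finite map \textit{generic} if it is not
a flexible Latt\`es map, its critical points $c_1,\dots,c_{2d-2}$ are
simple, and none of them is in the postcritical set.

\begin{theorem}[\cite{BE2}; \cite{BG} for flexible Latt\`es maps]
\label{th:BE}
All strictly postcritically finite maps belong to $\Sb_d$, and the generic
ones are dense in $\Sb_d$.

Let $f$ be generic and let $\ell\ge1$ be such that the points
$p_i=f^\ell(c_i)$ are periodic. Denote by $c_i(g)$, $p_i(g)$ their
continuations to rational maps $g$ near $f$. Then, in local charts at the
$p_i$, the map
\[
g\mapsto\big(g^\ell(c_i(g))-p_i(g)\big)_{1\le i\le 2d-2}
\]
is a submersion at $f$, and the kernel of its derivative is the tangent
space to the conjugacy class of $f$.
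\end{theorem}

Maps with a non-trivial automorphism form a proper closed analytic subset
of $\RR_d$. Since $L$ is continuous, $\mu_{\rm bif}$ gives this subset no
mass. Away from it $\RR_d$ is a manifold, and locally its points are
represented by a holomorphic family of rational maps.

\subsection{Active and passive critical points}
Let $(f_\lambda)$ be a holomorphic family of rational maps over a simply
connected domain in $\C$, with holomorphically marked critical points. A
critical point $c(\lambda)$ is \textit{passive} at a parameter if the
functions $\lambda\mapsto f_\lambda^k(c(\lambda))$ form a normal family
near this parameter; otherwise it is \textit{active}.

\begin{fact}
\label{fact:stab}
The following holds.
\begin{itemize}
\item[(A)] If all critical points are passive everywhere, then every
attracting or parabolic cycle continues over the whole family as an
attracting or parabolic cycle of the same period. The multiplier of an
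indifferent cycle stays constant.
\item[(B)] If $c$ is active at $\lambda_0$, then arbitrarily close to
$\lambda_0$ there is an isolated solution of an equation
$f_\lambda^k(c(\lambda))=p(\lambda)$, where $p(\lambda)$ is a repelling
periodic point depending holomorphically on $\lambda$.
\item[(C)] The basin of every attracting or parabolic cycle contains a
critical point.
\end{itemize}
\end{fact}

Part (A) is due to Ma\~n\'e, Sad, Sullivan and to Lyubich, see
\cite[Chapter 4]{Mc1}. Part (B) follows from Montel's theorem, see
\cite{Mc2}, \cite{DF}. Part (C) is Fatou's theorem \cite{Mi}.

\subsection{The fixed point index}
\label{subsec:index}
Let $z_0$ be an isolated fixed point of a holomorphic map $g$, of
multiplicity $m$. Its \textit{index} $\iota(g,z_0)$ is the residue of
$dz/(z-g(z))$ at $z_0$; it is invariant under holomorphic conjugacy
\cite{Mi}. If the multiplier is $e^{2\pi i\alpha}\ne1$, then
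\begin{equation}
\label{eq:index}
\iota(g,z_0)=\frac1{1-e^{2\pi i\alpha}}=-\frac1{2\pi i\alpha}+\varphi(\alpha),
\end{equation}
where $\varphi$ is holomorphic near $0$ and $\varphi(0)=1/2$.

Following the terminology of \cite{Bu}, we call $z_0$ \textit{virtually
attracting} if $\re\iota(g,z_0)>m/2$. For $m=1$ this means that $z_0$ is
attracting; for $m>1$ the multiplier is $1$. The sum of the indices and the
sum of the multiplicities of the fixed points in a disc are given by
contour integrals. Therefore, if $g_k\to g$ near a virtually attracting
fixed point $z_0$, then for large $k$ the maps $g_k$ have virtually
attracting fixed points tending to $z_0$.

\subsection{Horn maps and Lavaurs maps}
\label{subsec:horn}
The material of this subsection can be found in \cite{La}, \cite{Do},
\cite{Sh1}, \cite{Sh2}, \cite{Ep}, and \cite{BE1}.

Let $F$ be a rational map of degree at least two with a \textit{simple
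parabolic} fixed point $z_0$, that is, a fixed point of multiplicity two.
Set
\begin{equation}
\label{eq:kappa}
\kappa=2\pi i\,\big(1-\iota(F,z_0)\big);
\end{equation}
this is $2\pi i$ times the r\'esidu it\'eratif. Let $B$ be the full basin
of $z_0$. The attracting Fatou coordinate extends to a map
$\Phi:B\to\C$, and the inverse of the repelling Fatou coordinate extends
to a map $\Psi:\C\to\widehat\C$, so that
\[
\Phi(F(z))=\Phi(z)+1,\qquad \Psi(w+1)=F(\Psi(w)).
\]
The map $\Psi$ is univalent on a left half-plane.

The \textit{horn map} $H=\Phi\circ\Psi$ is defined on $\Psi^{-1}(B)$,
which contains all $w$ with $|\im w|$ large, and it commutes with
$w\mapsto w+1$. We choose the additive constant in $\Phi$ so that
\[
H(w)=w+o(1)\quad\text{as }\im w\to+\infty.
\]
Then
\[
H(w)=w+\kappa+o(1)\quad\text{as }\im w\to-\infty.
\]
The two ends of $H$ define maps $E^\pm(\zeta)=\zeta+O(\zeta^2)$ on a disc
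about $0$:
\[
E^+(e^{2\pi iw})=e^{2\pi iH(w)},\qquad
E^-(e^{-2\pi iw})=e^{-2\pi i(H(w)-\kappa)}.
\]
We refer to $E^\pm$ as the \textit{horn germs} of $F$. They depend only on
the germ of $F$ at $z_0$, up to the linear conjugacy that comes from the
choice of $\Psi$. \textit{We will write}
\[
E_\tau=e^{-2\pi i\tau}E.
\]
In this notation the map $H+\sigma$ is represented by $E^+_{-\sigma}$ at
the upper end and by $E^-_{\sigma+\kappa}$ at the lower end.

\begin{fact}[Continuity of horn germs]
\label{fact:cont}
Suppose that $F_k\to F$ uniformly near $z_0$ and that $F_k$ has a simple
parabolic fixed point tending to $z_0$. Then, with suitable normalizations,
the horn germs of $F_k$ converge to those of $F$ uniformly on a fixed disc
about $0$.
\end{fact}

This statement is local, so the degrees of the $F_k$ play no role in it.

\begin{fact}[Horn maps have finite type]
\label{fact:cover}
There is a set $S\subset\C$, consisting of finitely many orbits of
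$w\mapsto w+1$, such that $H:H^{-1}(\C\setminus S)\to\C\setminus S$ is a
covering.
\end{fact}

Here $S$ consists of the orbits of the points $\Phi(c)$, where $c\in B$ is
critical. Indeed, $\Phi$ is a covering over $\C\setminus S$, and $\Psi$ is
a covering over the complement of the closure of the postcritical set.

\begin{theorem}[Lavaurs' theorem]
\label{th:lavaurs}
Let $F_k\to F$ be rational maps of the same degree. Suppose that $F_k$ has
a fixed point tending to $z_0$ with multiplier $e^{2\pi i\alpha_k}$ and
that
\begin{equation}
\label{eq:phase}
N_k-1/\alpha_k\to\sigma\in\C
\end{equation}
for some integers $N_k\to+\infty$. Then $F_k^{N_k}$ converges locally
uniformly on $B$ to the \emph{Lavaurs map}
$L_\sigma(z)=\Psi(\Phi(z)+\sigma)$.
\end{theorem}

\section{Wall construction}
\label{sec:walls}

\subsection{The functions $\Delta$ and $\kappa$}
\label{subsec:coord}
Let $(F_\lambda)$ be a holomorphic family such that $F_{\lambda_0}$ has a
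simple parabolic fixed point $z_0$. Fix a small disc about $z_0$. For
$\lambda$ near $\lambda_0$ this disc contains exactly two fixed points,
counted with multiplicity. Write their multipliers as $e^{2\pi i\alpha}$,
$e^{2\pi i\alpha'}$ with $\alpha,\alpha'$ near $0$, and let $I(\lambda)$ be
the total index of the fixed points in the disc. Define
\[
\Delta(\lambda)=\alpha\alpha',\qquad
\kappa(\lambda)=2\pi i\,\big(\varphi(\alpha)+\varphi(\alpha')-I(\lambda)\big).
\]
Symmetric functions of the two fixed points are expressed by contour
integrals. Hence $\Delta$ and $\kappa$ are holomorphic in $\lambda$, and
they depend continuously on the family.

If the two fixed points coincide, then $\Delta=0$, the fixed point is
simple parabolic, and $\kappa(\lambda)$ agrees with \eqref{eq:kappa}.
Otherwise $\Delta\ne0$, and \eqref{eq:index} gives
\begin{equation}
\label{eq:sum}
\frac1\alpha+\frac1{\alpha'}=\kappa.
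\end{equation}

\subsection{Satellites}
The following standard consequence of Fact \ref{fact:cover} is the only
global property of horn maps that we need.

\begin{lemma}
\label{lem:nonid}
Let $E$ be a horn germ of a rational map $F$. For all $\tau\in\C$ and
$q\ge1$ the iterate $(E_\tau)^{\circ q}$ is not the identity.
\end{lemma}

\begin{proof}
Otherwise there is a $\sigma$ such that $G=H+\sigma$ satisfies
$G^q(w)=w+p$ on a half-plane, with $p$ constant. Let
\[
S_q=\bigcup_{j=0}^{q-1}G^j(S+\sigma),
\]
where images are taken whenever they are defined. This is a finite union
of orbits of $w\mapsto w+1$. By Fact \ref{fact:cover} and induction, every
path in the connected set $\C\setminus S_q$ lifts under $G^q$, starting
from any preimage of its initial point. Thus the inverse branch
$w\mapsto w-p$ continues along every such path as an inverse branch of
$G^q$. It follows that the domain of $H$ contains $\C\setminus(S_q-p)$.

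Hence the preimage of the Julia set under $\Psi$ is countable. This is
impossible, because the Julia set is uncountable and $\Psi$ omits at most
two values.
\end{proof}

\begin{definition}[Satellites]
\label{def:sat}
Let $g$ be holomorphic near $0$, with $g(0)=0$ and $g'(0)\ne0$. A
\emph{satellite} of $g$ is a virtually attracting fixed point different
from $0$ that lies in a round disc about $0$ on which $g$ is defined and
satisfies
\begin{equation}
\label{eq:near}
\left|\frac{g(\zeta)}{g'(0)\,\zeta}-1\right|<\frac12.
\end{equation}
\end{definition}

The existence of a satellite is invariant under linear conjugacy. For
$C>0$ consider the disc
\[
\HH_C=\{\tau\in\C:\ \im\tau>C|\tau|^2\},
\]
tangent to the real line at $0$. Note that $|\tau|<1/C$ on $\HH_C$. The
next lemma is an index count of the kind used in \cite{Bu}.

\begin{lemma}[Existence of satellites]
\label{lem:sat}
Let $E^*(\zeta)=\zeta+O(\zeta^2)$ be holomorphic on a disc $D_0$ about $0$.
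Let $q\ge1$ and $r\in\frac1q\Z$, and suppose that $(E^*_r)^{\circ q}$ is
not the identity. There are $C\ge4$ and $\varepsilon>0$ with the following
property. If $E(\zeta)=\zeta+O(\zeta^2)$ is holomorphic on $D_0$ and
$|E-E^*|<\varepsilon$ there, then $(E_{r+\tau})^{\circ q}$ has a satellite
for every $\tau\in\HH_C$.
\end{lemma}

\begin{proof}
Set $g_*=(E^*_r)^{\circ q}$ and $g=(E_{r+\tau})^{\circ q}$. The point $0$
is a fixed point of $g_*$ of finite multiplicity $m\ge2$. Choose a closed
disc $D$ about $0$ so small that $g_*$ is defined near $D$, has no other
fixed point in $D$, and satisfies $|g_*(\zeta)/\zeta-1|<1/4$ on $D$.

If $C$ is large and $\varepsilon$ is small, then $g$ is defined near $D$
and is as close to $g_*$ as we wish. So $g$ satisfies \eqref{eq:near} on
$D$ and has $m$ fixed points in $D$, counted with multiplicity, whose total
index is within $1$ of $\iota(g_*,0)$.

We have $g'(0)=e^{-2\pi iq\tau}\ne1$. By \eqref{eq:index}, for large $C$,
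\[
\re\iota(g,0)=-\frac{\im\tau}{2\pi q|\tau|^2}+\re\varphi(-q\tau)
\le1-\frac C{2\pi q}.
\]
The remaining fixed points in $D$ have total multiplicity $m-1$, and the
real part of their total index is at least
$\re\iota(g_*,0)-2+C/(2\pi q)$. For large $C$ this exceeds $(m-1)/2$, so
one of them is virtually attracting.
\end{proof}

\begin{lemma}[Satellites give cycles]
\label{lem:transfer}
Let $F_k\to F$ and $\sigma$ be as in Theorem \ref{th:lavaurs}. Let
$(E,\tau)$ be one of the pairs $(E^+,-\sigma)$, $(E^-,\sigma+\kappa)$, and
suppose that $(E_\tau)^{\circ q}$ has a satellite. Then there is an integer
$p$ such that, for large $k$, the map $F_k$ has an attracting or parabolic
periodic point whose period is greater than $1$ and divides $qN_k-p$.
Furthermore:
\begin{itemize}
\item if the satellite is attracting, then so is this periodic point;
\item in the case of $E^-$ we have $|p-q(\sigma+\kappa)|<1/4$.
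\end{itemize}
\end{lemma}

\begin{proof}
Let $G=H+\sigma$. Lift the satellite to a point $w$ in a left half-plane on
which $\Psi$ is univalent. Then $G^q(w)=w+p$ for some $p\in\Z$, and $w$ is
a virtually attracting fixed point of $G^q-p$.

Put $z=\Psi(w)\in B$. Since $L_\sigma\circ\Psi=\Psi\circ G$, the map
$L_{\sigma-p}\circ L_\sigma^{q-1}$ is defined near $z$, and $\Psi$
conjugates $G^q-p$ near $w$ to this map near $z$. Applying Theorem
\ref{th:lavaurs} to the integers $N_k$ and $N_k-p$, we obtain
\[
F_k^{qN_k-p}\to L_{\sigma-p}\circ L_\sigma^{q-1}\quad\text{near }z.
\]
By Subsection \ref{subsec:index}, the maps $F_k^{qN_k-p}$ have virtually
attracting fixed points $z_k\to z$. These are attracting or parabolic
periodic points of $F_k$, and they are attracting if the satellite is. As
$z\in B$, we have $F(z)\ne z$; hence $F_k(z_k)\ne z_k$ for large $k$.

Finally, consider the case of $E^-$ and let $g=(E_\tau)^{\circ q}$. On the
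lower half-plane corresponding to the disc of Definition \ref{def:sat} we
have
\[
G^q(v)-v-q(\sigma+\kappa)=-\frac1{2\pi i}\log\frac{g(\zeta)}{g'(0)\,\zeta},
\qquad\zeta=e^{-2\pi iv},
\]
with the principal logarithm: the two sides differ by an integer and both
tend to $0$ at the end. By \eqref{eq:near} the right-hand side has modulus
at most $(\log2)/2\pi<1/4$. It remains to take $v=w$.
\end{proof}

\subsection{Walls}

\begin{proposition}
\label{prop:walls}
Let $(f_\lambda)$ be a holomorphic family of rational maps over a complex
manifold, and let $\NN$ be the set of parameters without attracting cycles.
Suppose that an iterate $f_{\lambda_0}^m$ has a simple parabolic fixed
point, with invariant $\kappa_0$ and horn germs $E^\pm$, such that for some
$C>0$:
\begin{itemize}
\item[(W1)] $|\re\kappa_0|<\im\kappa_0<1/(20C)$;
\item[(W2)] $E^+_\tau$ and $E^-_\tau$ have satellites for all
$\tau\in\HH_C$.
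\end{itemize}
Then $\lambda_0$ has a neighborhood $\UU$ such that every connected subset
of $\NN\cap\UU$ containing $\lambda_0$ consists of parameters with a
parabolic cycle.
\end{proposition}

\begin{proof}
We use the notation of Subsection \ref{subsec:coord} for
$F_\lambda=f_\lambda^m$, and we write $y=\im\kappa_0$.

\textbf{The position along the strip.} Where $\Delta\ne0$, by
\eqref{eq:sum} we can write
\[
\frac1\alpha=\frac\kappa2+\xi,\qquad\frac1{\alpha'}=\frac\kappa2-\xi,
\qquad\text{where }\ \xi^2=\frac{\kappa^2}4-\frac1\Delta.
\]
Exchanging the two fixed points changes the sign of $\xi$. Define
$X(\lambda)=|\re\xi|$ if $\Delta\ne0$, and $X(\lambda)=\infty$ if
$\Delta=0$.

If $\lambda\in\NN$ and $\Delta\ne0$, then neither fixed point is
attracting. Thus $\im(1/\alpha)\ge0$ and $\im(1/\alpha')\ge0$; that is,
\begin{equation}
\label{eq:strip}
|\im\xi|\le\tfrac12\im\kappa.
\end{equation}
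Since $|\xi|\to\infty$ as $\Delta\to0$, it follows that the restriction of
$X$ to $\NN$ is a continuous function with values in $[0,\infty]$ near
$\lambda_0$.

\textbf{The position of the walls.} If $\zeta\ne0$ is a multiple fixed
point of $E^\pm_\tau$, then $\zeta$ is a critical point of the function
$E^\pm(\zeta)/\zeta$ and $e^{2\pi i\tau}$ is the corresponding critical
value. This function is not constant, by Lemma \ref{lem:nonid}. So such
fixed points exist for only countably many $\tau$, which we call
exceptional. Choose $s\in(0,y)$ so that neither of the numbers
$\frac12\re\kappa_0\pm s$ is the real part of an exceptional $\tau$.

We claim that $\lambda_0$ has a neighborhood $\UU$ such that $X$ takes no
value in $s+\Z$ on $\NN\cap\UU$. If not, there are $\lambda_k\in\NN$ with
$\lambda_k\to\lambda_0$ and $X(\lambda_k)=N_k+s$, where $N_k\in\Z$. By
continuity of $X$ we have $N_k\to+\infty$. Label the fixed points so that
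$\re\xi_k=N_k+s$. By \eqref{eq:strip} we may assume that $\im\xi_k\to t$,
where $|t|\le y/2$. Then \eqref{eq:phase} holds with
$\sigma=-\kappa_0/2-s-it$. The two ends of $H+\sigma$ are
$E^+_{\tau_+}$ and $E^-_{\tau_-}$, where
\[
\tau_+=-\sigma=\frac{\kappa_0}2+(s+it),\qquad
\tau_-=\sigma+\kappa_0=\frac{\kappa_0}2-(s+it).
\]
One of these two numbers, call it $\tau$, satisfies $\im\tau\ge y/2$.
By (W1) we have $|\tau|\le3y$ and
\[
C|\tau|^2\le9Cy^2<y/2\le\im\tau.
\]
By (W2) the corresponding germ has a satellite. As $\tau$ is not
exceptional, the satellite is a simple fixed point, so it is attracting.
By Lemma \ref{lem:transfer} the map $f_{\lambda_k}$ has an attracting cycle
for large $k$. This contradicts $\lambda_k\in\NN$ and proves the claim.

\textbf{Conclusion.} The image under $X$ of a connected subset of
$\NN\cap\UU$ containing $\lambda_0$ is a connected subset of $[0,\infty]$
that contains $\infty$ and misses $s+\Z$. Such a set is $\{\infty\}$.
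Therefore $\Delta$ vanishes on the given subset.
\end{proof}

\section{Biquadratic slices}
\label{sec:slices}

In Proposition \ref{prop:walls} the invariant $\kappa_0$ must be small
compared with a constant that depends on the horn germs. We achieve this by
perturbing one fixed map with $\kappa=0$.

\subsection{A parabolic point with $\kappa=0$}
Consider the family
\[
P_{a,b}(u)=(u^2+a)^2+b.
\]
For $x\ne0$ put
\[
a(x)=\frac1{4x}-x^2,\qquad b(x)=x-\frac1{16x^2},\qquad T=8x^3.
\]
A direct expansion gives
\begin{equation}
\label{eq:expansion}
P_{a(x),b(x)}(x+z)=x+z+Az^2+4xz^3+z^4,\qquad A=\frac{1+T}{2x}.
\end{equation}
Let $x_*=\frac12e^{\pi i/6}$, so that $T=i$. Write
$(a_*,b_*)=(a(x_*),b(x_*))$ and $P_*=P_{a_*,b_*}$. We remark that
$a_*=\ovl{b_*}$. Thus $P_*$ is the second iterate of $\bar z^2+b_*$, and
$b_*$ is one of the points where the index crosses $1$ on a parabolic arc
of the tricorn; compare \cite{HS}.

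\begin{lemma}
\label{lem:model}
The point $x_*$ is a simple parabolic fixed point of $P_*$ with $\kappa=0$.
The functions $(\Delta,\kappa)$ are local coordinates on $\C^2$ at
$(a_*,b_*)$.
\end{lemma}

\begin{proof}
For $x$ near $x_*$ we have $A\ne0$ in \eqref{eq:expansion}. So $x$ is a
simple parabolic fixed point, and its index is $4x/A^2=2T/(1+T)^2$. Along
the curve $x\mapsto(a(x),b(x))$ we therefore have
\[
\Delta=0,\qquad\kappa=2\pi i\,\frac{1+T^2}{(1+T)^2},
\]
and $\kappa$ has a simple zero at $x_*$. It remains to check that
$d\Delta\ne0$. The two fixed points of $P_*+\epsilon$ near $x_*$ are
$x_*\pm\sqrt{-\epsilon/A}+O(\epsilon)$. Their multipliers are
$1\pm2A\sqrt{-\epsilon/A}+O(\epsilon)$. Hence
$\Delta=-A\epsilon/\pi^2+o(\epsilon)$.
\end{proof}

\subsection{Rescaled return maps}
The argument below is the rescaling by which McMullen \cite{Mc2} proved the
universality of $\MM$; versions with several critical points appear in
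\cite{BE2} and \cite{Ga2}. We send each of two critical points close to the
other one.

\begin{proposition}
\label{prop:slices}
Let $\OO\subset\RR_d$ be an open set that meets $\Sb_d$. There is an open
set $\OO'\subset\OO$, represented by a holomorphic family
$(f_\lambda)_{\lambda\in\OO'}$ with marked critical points
$c_1,\dots,c_{2d-2}$, with the following property. For all large $n$ there
are a holomorphic map $\lambda_n$ from the unit ball about $(a_*,b_*)$ to
$\OO'$, an integer $m_n\ge1$, and a number $r_n\in\C\setminus\{0\}$ such
that:
\begin{itemize}
\item on the image of $\lambda_n$ the points $c_i$ with $i\ge3$ land
persistently on repelling cycles;
\item the rational maps
\[
F^{(n)}_{a,b}(u)=
\frac{f_\lambda^{m_n}\big(c_1(\lambda)+r_nu\big)-c_1(\lambda)}{r_n},
\qquad\lambda=\lambda_n(a,b),
\]
converge to $P_{a,b}(u)$ as $n\to\infty$, locally uniformly in $(a,b,u)$.
\end{itemize}
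\end{proposition}

\begin{proof}
By Theorem \ref{th:BE} and the remark after it, $\OO$ contains a generic
strictly postcritically finite map without non-trivial automorphisms. Let
$\OO'\subset\OO$ be a small chart centered at this map, which corresponds
to $\lambda=0$. Choose the coordinate on the sphere so that the critical
points are finite. Choose $\ell\ge1$ so that, with
$g_\lambda=f_\lambda^\ell$, each point $p_i=g_0(c_i(0))$ is fixed by $g_0$.

Let $p_i(\lambda)$ be the continuation of $p_i$ and let $\rho_i(\lambda)$
be its multiplier; we may assume that $|\rho_i|>1$ on $\OO'$. Let
$\psi_{i,\lambda}:\C\to\widehat\C$ be a Poincar\'e function depending
holomorphically on $\lambda$:
\[
\psi_{i,\lambda}(0)=p_i(\lambda),\quad\psi_{i,\lambda}'(0)\ne0,\quad
\psi_{i,\lambda}(\rho_i(\lambda)w)=g_\lambda(\psi_{i,\lambda}(w)).
\]
No critical point of the central map is postcritical, so $c_i(0)$ is a
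simple critical point of $g_0$. Hence for small $z$
\[
g_\lambda(c_i(\lambda)+z)=
\psi_{i,\lambda}\big(t_i(\lambda)+z^2e_i(\lambda,z)\big),
\]
where $t_i,e_i$ are holomorphic, $t_i(0)=0$, and $e_i(0,0)\ne0$. Therefore
\begin{equation}
\label{eq:iterate}
g_\lambda^{n+1}(c_i(\lambda)+z)=\psi_{i,\lambda}
\big(\rho_i(\lambda)^nt_i(\lambda)+\rho_i(\lambda)^nz^2e_i(\lambda,z)\big).
\end{equation}
By Theorem \ref{th:BE} the $t_i$ are local coordinates. From now on we
restrict to the surface where $t_i=0$ for all $i\ge3$; this ensures the
first claim. Let $\{i,j\}=\{1,2\}$.

The central map has no exceptional points, so there is a $w_i\in\C$ with
$\psi_{i,0}(w_i)=c_j(0)$. Critical values of $\psi_{i,0}$ are postcritical,
so $\psi'_{i,0}(w_i)\ne0$. Use the variables $\theta_i=\rho_i(0)^nt_i$, and
let $(\theta_1,\theta_2)$ range over a fixed small bidisc about
$(w_1,w_2)$. Then $\lambda$ is exponentially small in $n$, and consequently
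$(\rho_i(\lambda)/\rho_i(0))^n\to1$ uniformly. By \eqref{eq:iterate},
\[
B_i:=g_\lambda^{n+1}(c_i(\lambda))-c_j(\lambda)\ \longrightarrow\
\psi_{i,0}(\theta_i)-c_j(0)
\]
uniformly on the bidisc. The limit of $(B_1,B_2)$ is a local biholomorphism
sending $(w_1,w_2)$ to $0$. So for large $n$ the map $(B_1,B_2)$ has a
holomorphic inverse on a fixed neighborhood of $0$, and these inverses
converge uniformly.

Put $A_i=\psi'_{i,0}(w_i)\,e_i(0,0)\,\rho_i(0)^n$ and choose
$s_1,s_2\ne0$ such that
\[
A_1s_1^2=s_2,\qquad A_2s_2^2=s_1.
\]
Then $s_i^3=1/(A_i^2A_j)$, so $s_1,s_2\to0$. Define $\lambda_n(a,b)$ by
the equation $(B_1,B_2)=(s_2a,\,s_1b)$. For these parameters
$\theta_i\to w_i$ uniformly. If $z=s_iu$ with $u$ bounded, then the second
term in the argument of $\psi_{i,\lambda}$ in \eqref{eq:iterate} is
$O(s_j)$, and we get
\[
g_\lambda^{n+1}(c_i(\lambda)+s_iu)=c_j(\lambda)+B_i+s_j\big(u^2+o(1)\big).
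\]
Thus, in the rescaled coordinates at $c_1$ and $c_2$, the map
$g_\lambda^{n+1}$ converges to $u^2+a$ on the way from $c_1$ to $c_2$ and
to $u^2+b$ on the way back. The second claim follows with
$m_n=2\ell(n+1)$ and $r_n=s_1$.
\end{proof}

\section{Proof of Theorems \ref{th:main2} and \ref{th:main1}}
\label{sec:proof}

\subsection{Proof of Theorem \ref{th:main2}}
Apply Proposition \ref{prop:slices} to $\OO$. The functions
$(\Delta,\kappa)$ of the family $F^{(n)}_{a,b}$, defined using a fixed small
disc about $x_*$, converge near $(a_*,b_*)$ to those of the family
$P_{a,b}$. By Lemma \ref{lem:model}, there is a $\delta>0$ such that for
large $n$ the map $(a,b)\mapsto(\Delta,\kappa)$ has a holomorphic inverse
branch on the bidisc
\[
\BB=\{|\Delta|<\delta,\ |\kappa|<\delta\},
\]
and these branches converge. We reparametrize by $\BB$ and write
$F^{(n)}[\Delta,\kappa]$ for the resulting family. The map
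$F^{(n)}[0,\kappa]$ has a simple parabolic fixed point with invariant
$\kappa$, and
\begin{equation}
\label{eq:conv}
F^{(n)}[0,\kappa]\to P_*\ \text{ near }x_*,\qquad
\text{as }n\to\infty\text{ and }\kappa\to0.
\end{equation}

\subsection*{Step 1: the choice of constants}
By Lemma \ref{lem:nonid}, we may apply Lemma \ref{lem:sat} to the horn
germs of $P_*$ for all $q$ and $r$.

First apply it to both germs with $q=1$ and $r=0$; let $C\ge4$ be the
larger of the two constants. By \eqref{eq:conv} and Fact \ref{fact:cont},
there is an $h>0$ with $2h<\min(\delta,1/(20C))$ such that for all large
$n$:
\begin{itemize}
\item[(a)] if $|\kappa|\le2h$, then the horn germs of $F^{(n)}[0,\kappa]$
satisfy (W2).
\end{itemize}
Since $ih\in\HH_C$, we can fix an integer $q\ge2$ such that
\begin{equation}
\label{eq:q}
ih-1/q\in\HH_C.
\end{equation}
Next apply Lemma \ref{lem:sat} to the lower horn germ of $P_*$ with this
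$q$ and $r=-1/q$. Every disc $\HH_{C'}$ contains $i\eta$ for small
$\eta>0$. Using \eqref{eq:conv} and Fact \ref{fact:cont} again, we find an
$\eta>0$ with $\eta<\min(h,1/(4q))$ such that for all large $n$:
\begin{itemize}
\item[(b)] if $E^-$ is the lower horn germ of $F^{(n)}[0,i\eta]$, then
$(E^-_{i\eta-1/q})^{\circ q}$ has a satellite.
\end{itemize}

\textit{We now fix $n$} satisfying (a) and (b) and drop it from the
notation. A point of $\BB$ determines a rational map $f\in\OO'$ of degree
$d$, and $F[\Delta,\kappa]$ is affinely conjugate to $f^m$, where $m=m_n$.
Consider the rectangle
\[
\QQ=\{\kappa:\ |\re\kappa|<\eta/4,\ \ \eta/2<\im\kappa<3h/2\}.
\]
It contains $i\eta$ and $ih$. Every $\kappa_0\in\ovl\QQ$ satisfies (W1)
and $|\kappa_0|\le2h$.

\subsection*{Step 2: curves with an active critical point}
For a large integer $N$ put $\alpha_N=1/(N+1/q)$ and
\[
\CC_N=\left\{\left(\frac{\alpha_N^2}{\kappa\alpha_N-1},\ \kappa\right):\
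\kappa\in\QQ\right\}\subset\BB.
\]
By \eqref{eq:sum}, the numbers $\alpha,\alpha'$ are the roots of
$\alpha^2-\kappa\Delta\alpha+\Delta=0$. Hence a parameter with
$\kappa\in\QQ$ is on $\CC_N$ if and only if one of $\alpha,\alpha'$ equals
$\alpha_N$. As $\alpha_N$ is rational, every map $F$ on $\CC_N$ has a
parabolic fixed point with multiplier $e^{2\pi i\alpha_N}\ne1$.

We claim that for every large $N$ one of the points $c_1,c_2$ is active
somewhere in the one-dimensional family $\CC_N$.

For fixed $\kappa\in\QQ$ and $N\to\infty$, the maps on $\CC_N$ converge to
$F[0,\kappa]$, and \eqref{eq:phase} holds with $\sigma=-1/q$. We apply
Lemma \ref{lem:transfer} at the lower end for two values of $\kappa$.

\textbf{The value $\kappa=ih$.} By (a) and \eqref{eq:q}, the germ
$E^-_{\sigma+\kappa}$ itself has a satellite. Since
$|\sigma+\kappa|<1/C\le1/4$, the integer $p$ of Lemma \ref{lem:transfer}
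is $0$. So for large $N$ the corresponding map $F$ on $\CC_N$ has an
attracting or parabolic periodic point whose period $k_1>1$ divides $N$.

\textbf{The value $\kappa=i\eta$.} By (b), the $q$-th iterate of
$E^-_{\sigma+\kappa}$ has a satellite. Since
$q(\sigma+\kappa)=-1+iq\eta$ and $q\eta<1/4$, we have $p=-1$. So for large
$N$ the corresponding map $F$ on $\CC_N$ has an attracting or parabolic
periodic point whose period $k_2>1$ divides $qN+1$.

The integers $N$ and $qN+1$ are coprime, so $1$, $k_1$, $k_2$ are pairwise
different. Suppose that $c_1$ and $c_2$ are passive on all of $\CC_N$. Then
all critical points of $f$ are passive there. By Fact \ref{fact:stab} (A),
every map $f$ on $\CC_N$ has attracting or parabolic periodic points whose
periods under $f^m$ are $1$, $k_1$, and $k_2$. These points belong to three
different cycles of $f$. By Fact \ref{fact:stab} (C), at least three
critical points of $f$ are in the Fatou set. But all critical points other
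than $c_1,c_2$ land on repelling cycles. This contradiction proves the
claim.

\subsection*{Step 3: strictly postcritically finite maps}
Let us show that for large $N$ there are strictly postcritically finite
parameters in $\BB$ arbitrarily close to $\CC_N$.

Suppose that $c_1$ is active somewhere on $\CC_N$; the case of $c_2$ is
symmetric. By Fact \ref{fact:stab} (B), some equation $f^k(c_1)=p$, with
$p$ a repelling periodic point, has a solution $\lambda'\in\CC_N$ that is
isolated on $\CC_N$. The point $p$ continues holomorphically to a
neighborhood of $\lambda'$ in $\BB$, and there the same equation defines an
analytic curve. Parametrizing one of its branches, we get a non-constant
holomorphic disc through $\lambda'$ that is not contained in $\CC_N$. If
the disc is small, then along it all critical points except possibly $c_2$
land persistently on repelling cycles.

At $\lambda'$ the map $F$ has a fixed point near $x_*$ with multiplier
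$e^{2\pi i\alpha_N}\ne1$. This fixed point continues holomorphically along
the disc. Its multiplier is not constant, since otherwise the disc would
lie in $\CC_N$. By Fact \ref{fact:stab} (A), applied to arbitrarily small
subdiscs, some critical point is active at $\lambda'$ along the disc. This
point can only be $c_2$. By Fact \ref{fact:stab} (B), the disc contains
parameters arbitrarily close to $\lambda'$ for which $c_2$ also lands on a
repelling cycle. These parameters are strictly postcritically finite.

\subsection*{Step 4: the map $f_0$}
For each large $N$ choose a strictly postcritically finite parameter in
$\BB$ within distance $1/N$ of $\CC_N$. On $\CC_N$ we have
$\Delta=O(N^{-2})$. Hence a subsequence of the chosen parameters converges
to a point $(0,\kappa_0)$ with $\kappa_0\in\ovl\QQ$. Let $f_0\in\OO'$ be
the corresponding map. By Theorem \ref{th:BE}, $f_0\in\Sb_d$.

The iterate $f_0^m$ is conjugate to $F[0,\kappa_0]$. So it has a simple
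parabolic fixed point that satisfies (W1), by the choice of $\QQ$, and
(W2), by (a). We apply Proposition \ref{prop:walls} at $f_0$ to the whole
$(2d-2)$-dimensional family over $\OO'$. It gives a neighborhood $\UU$ of
$f_0$ in $\RR_d$ such that the component of $f_0$ in $\NN_d\cap\UU$
consists of maps with a parabolic cycle. \qed

\subsection{Proof of Theorem \ref{th:main1} and Corollary \ref{cor:main}}
Let $\Sb_d\subset\XX\subset\NN_d$, and let $\OO$, $f_0$, $\UU$ be as in
Theorem \ref{th:main2}. Suppose that $f_0$ has a connected neighborhood in
$\XX$ that is contained in $\UU$. Then every map in this neighborhood has a
parabolic cycle. On the other hand, $f_0\in\Sb_d$, so by Theorem
\ref{th:BE} the neighborhood contains a strictly postcritically finite map,
and such a map has no parabolic cycle. Therefore $\XX$ is not locally
connected at $f_0$. Since $\OO$ is an arbitrary open set meeting $\Sb_d$,
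the points $f_0$ are dense in $\Sb_d$. The case $\XX=\Sb_d$ is Theorem
\ref{th:main1}.

The Julia set of a strictly postcritically finite map is the whole sphere,
and a map with this property has no attracting cycle. So the closure of the
set of such maps lies between $\Sb_d$ and $\NN_d$. This completes the first
part of Corollary \ref{cor:main}.

Finally, a continuous image in $\RR_d$ of a locally connected compact
metric space is locally connected. If such an image were a subset of
$\Sb_d$ with non-empty interior in $\Sb_d$, then $\Sb_d$ would be locally
connected at all points of this interior. This contradicts Theorem
\ref{th:main1}. \qed

\end{document}
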